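\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\mass}{\mathbf{M}}

\begin{document}

\title[Stability of the isoembolic inequality]
{Intrinsic flat stability of Berger's isoembolic inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berger proved that the unit sphere has the least volume among closed
Riemannian $n$-manifolds of injectivity radius at least $\pi$, and that it is
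the only minimizer. We show that this rigidity is stable in every dimension,
with no assumption on curvature. If the volume is almost minimal, then the
manifold is close to the round sphere in the intrinsic flat, Gromov-Hausdorff
and spectral senses. For oriented manifolds the intrinsic flat statement needs
no bound on the injectivity radius or the diameter: it suffices that most
geodesics of length $\pi$ are minimizing.
\end{abstract}

\maketitle

\section{Introduction}

Let $\omega_n$ be the volume of the unit sphere $\Sph^n$. The isoembolic
inequality of Berger \cite{Berger} says that a closed Riemannian $n$-manifold
with $\inj(M)\ge\pi$ has
\be
\vol(M)\ge\omega_n,
\ee
and that equality holds only when $M$ is isometric to $\Sph^n$. It rests on
the work of Berger and Kazdan on the Blaschke conjecture for spheres
\cite[Appendices D and E]{Besse}. It is one of the few sharp volume
inequalities that hold in all dimensions without a hypothesis on curvature or
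topology. Its equality case raises a stability problem.

\begin{quest}\label{quest-main}
Let $M_j$ be closed $n$-manifolds with $\inj(M_j)\ge\pi$ and
$\vol(M_j)\to\omega_n$. Must $M_j$ converge to the round sphere?
\end{quest}

The closest earlier result is the pinching theorem of Croke
\cite{Croke-pinching}, which shows that $M_j$ is eventually homeomorphic to a
sphere. Croke also found curvature free lower bounds for the volumes of balls
\cite{Croke-isop,Croke-volume}, and these make the sequence precompact in the
Gromov-Hausdorff topology. As far as we know the limit metrics have not been
identified. Colding \cite{Colding} solved the parallel problem for manifolds
with $\mathrm{Ric}\ge n-1$ and almost \emph{maximal} volume. His proof uses
the lower Ricci bound, as does the compactness theorem of Anderson-Cheeger
\cite{AC}. No such bound holds here (Example~\ref{ex-curv}).

We answer Question~\ref{quest-main} affirmatively. In fact we work in a larger
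class, in which a small proportion of the geodesics may behave arbitrarily.
All manifolds below are smooth, closed and connected, of dimension $n\ge2$.
We write $d\xi$ for the Liouville probability measure on the unit tangent
bundle $SM$, and $\gamma_\xi$ for the geodesic with initial velocity $\xi$.

\begin{defn}
For $\delta\ge0$, let $\mathcal{B}_n(\delta)$ be the class of Riemannian
$n$-manifolds $(M,g)$ such that $\vol(M)\le\omega_n+\delta$ and the set
\be\label{good}
\mathcal{G}=\{\xi\in SM:\ d(\gamma_\xi(0),\gamma_\xi(\pi))=\pi\}
\ee
has measure at least $1-\delta$.
\end{defn}

\begin{thm}\label{thm-main}
Given $n\ge2$ and $\epsilon>0$, there is a $\delta=\delta(\epsilon,n)>0$ such
that every oriented $M\in\mathcal{B}_n(\delta)$ satisfies
\be
d_{\mathcal F}(M,\Sph^n)<\epsilon
\qquad\text{and}\qquad
|\vol(M)-\omega_n|<\epsilon .
\ee
Moreover there is a $\sqrt{n+1}$-Lipschitz map $\Psi:M\to\E^{n+1}$ with
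\be\label{almost-isom}
\int_M \Big(\,|\Psi^*g_{\E}-g|+\big||\Psi|-1\big|\,\Big)<\epsilon .
\ee
\end{thm}

Here $d_{\mathcal F}$ is the intrinsic flat distance of Sormani-Wenger
\cite{SW}. It cannot be replaced by the Gromov-Hausdorff distance, because
members of $\mathcal{B}_n(\delta)$ may have deep thin wells
(Example~\ref{ex-well}). Under Berger's hypothesis there are no wells, and we
obtain more. Let $V(r)$ be the volume of a ball of radius $r$ in $\Sph^n$, and
let $0=\lambda_0<\lambda_1\le\cdots$ denote the eigenvalues of the Laplacian.

\begin{thm}\label{thm-inj}
Given $n\ge2$, $\epsilon>0$ and $L\in\mathbb{N}$, there is a
$\delta=\delta(\epsilon,n,L)>0$ with the following property. If
$\inj(M)\ge\pi$ and $\vol(M)\le\omega_n+\delta$, then $M$ is orientable,
\be
d_{GH}(M,\Sph^n)<\epsilon,\qquad d_{\mathcal F}(M,\Sph^n)<\epsilon,
\ee
and for all $x\in M$, $r>0$ and $l\le L$,
\be
|\vol(B(x,r))-V(r)|<\epsilon,\qquad
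|\lambda_l(M)-\lambda_l(\Sph^n)|<\epsilon .
\ee
\end{thm}

Our constants $\delta$ are not explicit, and we do not decide whether $M$ in
Theorem~\ref{thm-inj} must be diffeomorphic to the standard sphere.

We argue by compactness, following the work of Huang, Lee and Sormani \cite{HLS} on the
positive mass theorem for graphs. Instead of estimating a distance, they
extract a limit space together with a Lipschitz map to Euclidean space. They
determine the boundary values of the map. Then they trap the volume of the
limit between that of the minimizer with these boundary values and a sharp
upper bound, so that equality identifies the limit. In our problem no map to
Euclidean space is given, and $M$ has no boundary. We build the map from the
functions $\cos d(y,\cdot)$ and use a loosely analogous trapping argument on geodesic
segments of length $\pi$. Volume convergence forces these functions to take
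opposite values at the two ends of a segment. Wirtinger's inequality describes
the minimizers with such boundary values, and the matching upper bound comes
from the volumes of balls.

Some other ideas are borrowed as well. Averaging a one dimensional inequality
over the geodesic flow is classical \cite{Green,Croke-isop}. Colding
\cite{Colding} also shows that cosines of distance functions almost solve
$F''+F=0$ along most geodesics, although he deduces this from the Bochner
formula. To rule out cancellation we use Allard's strong constancy lemma
\cite{Allard}.

Section~\ref{sect-back} collects the earlier results that we need. In
Section~\ref{sect-vol} we show that the Jacobian of the exponential map is
close in $L^1$ to that of the sphere. In Section~\ref{sect-lim} we discard a
set of small volume, extract a limit space, and find its antipodal points. In
Section~\ref{sect-round} we show that the limit is $\Sph^n$. In
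Section~\ref{sect-map} we study the maps to Euclidean space and count their
preimages. The two theorems are proven in Sections~\ref{sect-main}
and~\ref{sect-inj}. The appendix contains the version of Allard's lemma used
in Section~\ref{sect-map}.

\section{Background}\label{sect-back}

\subsection{Gromov-Hausdorff and Intrinsic Flat Convergence}

Suppose that compact metric spaces $K_j$ have bounded diameters and that, for
each $r>0$, their $r$-separated subsets have bounded cardinality. Gromov
\cite{Gromov} proved that a subsequence then admits distance preserving
embeddings into one compact metric space $Z$, in which it converges in the
Hausdorff sense.

We use the integral currents of Ambrosio-Kirchheim \cite{AK}. An oriented
manifold $M$ defines a current $[M]$ of mass $\mass([M])=\vol(M)$. The flat
distance between integral currents $T_1,T_2$ in a complete metric space is the
infimum of $\mass(A)+\mass(B)$ over integral currents with
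$T_1-T_2=A+\partial B$. The intrinsic flat distance
$d_{\mathcal F}(M_1,M_2)$ is the infimum of the flat distances between the
images of $[M_1]$ and $[M_2]$ under distance preserving embeddings into a
common complete metric space \cite{SW}.

\begin{thm}[\cite{AK}, \cite{Wenger}]\label{thm-compact}
Let $T_j$ be integral $n$-currents in $\ell^\infty$, supported in one compact
set, with $\mass(T_j)+\mass(\partial T_j)$ bounded. Then a subsequence
converges to an integral current, both weakly and in the flat distance.
\end{thm}

\begin{thm}[Portegies \cite{Portegies}]\label{thm-Port}
If $M_j$ and $M$ are oriented Riemannian manifolds with
$d_{\mathcal F}(M_j,M)\to0$ and $\vol(M_j)\to\vol(M)$, then
$\limsup_j\lambda_l(M_j)\le\lambda_l(M)$ for every $l$.
\end{thm}

\begin{example}\label{ex-well}
Let $r$ be the distance from a point of $\Sph^n$. Multiply the metric by $u^2$,
where $u\ge1$ is smooth, equals $1$ outside a tiny ball, and is a truncation of
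$1/(r|\log r|)$ inside it. The added volume can be made arbitrarily small while
the diameter is arbitrarily large. Distances do not decrease, so the half great
circles that miss the ball still minimize. Thus for every $\delta>0$ the class
$\mathcal{B}_n(\delta)$ contains manifolds of arbitrarily large diameter.
\end{example}

\subsection{Manifolds with Large Injectivity Radius}

The following facts are needed only for Theorem~\ref{thm-inj}.

\begin{thm}[Croke \cite{Croke-isop,Croke-pinching}]\label{thm-Croke}
There is a constant $c_n>0$ such that if $\inj(M)\ge\pi$, then:
\begin{enumerate}
\item every smooth domain $\Omega$ in a ball of radius less than $\pi/2$
satisfies $\vol(\partial\Omega)^n\ge c_n\vol(\Omega)^{n-1}$;
\item $\vol(B(x,r))\ge c_nr^n$ for all $x\in M$ and $r\le\pi/2$;
\item if $\vol(M)\le\omega_n+c_n$, then $M$ is homeomorphic to $\Sph^n$.
\end{enumerate}
\end{thm}

\begin{example}\label{ex-curv}
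Let $\psi\ge0$ be smooth, supported in $[\eta,2\eta]$, with integral $\eta$.
Solve $f''+f=\psi$ with $f(0)=0$ and $f'(0)=1$, up to the first zero $r_1$ of
$f'$. Double the disk $dr^2+f^2g_{\Sph^{n-1}}$ along its boundary. Since
$f''+f\ge0$ and $f^2+f'^2\ge1$, all sectional curvatures are at most $1$.
The function $H=\int_r^{r_1}f$ has Hessian $-f'g$, and $0<f'\le H$ in the open
disk. So a closed geodesic that is not in the equator visits both halves, and
by Sturm comparison each visit has length at least $\pi$. The equator has
radius at least $1$. Klingenberg's lemma now gives $\inj\ge\pi$. As $\eta\to0$
the volume tends to $\omega_n$, while the minimum of the radial Ricci
curvature $(n-1)(1-\psi/f)$ tends to $-\infty$.
\end{example}

\subsection{The Berger-Kazdan Inequality}

Let $J(\xi,\tau)$ be the volume density in geodesic polar coordinates when
$\tau$ is less than the cut distance of $\xi$, and let $J(\xi,\tau)=0$
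otherwise. On $\Sph^n$ it equals $J_0(\tau)$, which is $\sin^{n-1}\tau$ for
$\tau\le\pi$ and $0$ for $\tau>\pi$. For bounded measurable $\Phi$,
\be\label{polar}
\int_M\int_M\Phi(x,z)\,dx\,dz=\omega_{n-1}\vol(M)\int_{SM}\int_0^\infty
\Phi(\gamma_\xi(0),\gamma_\xi(\tau))\,J(\xi,\tau)\,d\tau\,d\xi .
\ee
We will often use that the geodesic flow $\phi_t$ preserves $d\xi$.

The next lemma is the logarithmic form of the Berger-Kazdan inequality. It is
implicit in \cite[Appendices D and E]{Besse}, and we recall the argument.

\begin{lem}\label{lem-BK}
If $\xi\in\mathcal{G}$, then
\be\label{BK}
\iint_{0<s<t<\pi}J_0(t-s)\log\frac{J(\phi_s\xi,t-s)}{J_0(t-s)}\,ds\,dt\ge0 .
\ee
\end{lem}

\begin{proof}
In a parallel normal frame along $\gamma_\xi$, let $A$ be the Jacobi tensor
with $A(0)=0$ and $A'(0)=I$. It is invertible on $(0,\pi)$. Write
$(\det A(t))^{1/(n-1)}=e^{w(t)}\sin t$. The function $w$ is bounded near $0$
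and is $O(|\log(\pi-t)|)$ near $\pi$, so it is integrable.

The Jacobi tensor that vanishes at $s$ with derivative $I$ is
\[
A(t)\Big(\int_s^t(A^TA)^{-1}dr\Big)A(s)^T .
\]
By Minkowski's determinant inequality,
\[
\left(\frac{J(\phi_s\xi,t-s)}{J_0(t-s)}\right)^{\frac1{n-1}}
\ge e^{w(s)+w(t)}\int_s^te^{-2w}\,d\nu_{s,t},\qquad
d\nu_{s,t}=\frac{\sin s\,\sin t}{\sin(t-s)}\,\frac{dr}{\sin^2r}.
\]
Since $\nu_{s,t}$ is a probability measure on $[s,t]$, the logarithm of the
right side is at least $w(s)+w(t)-2\int w\,d\nu_{s,t}$. Put $S=\int_0^\pi J_0$.
Using $J_0(\pi-\tau)=J_0(\tau)$, the integral of this last expression against
$J_0(t-s)$ is
\[
\int_0^\pi w(r)\Big(S-\frac{2q(r)}{\sin^2r}\Big)dr,\qquad
q(r)=\int_0^r\!\!\int_r^\pi\sin^{n-2}(t-s)\sin s\,\sin t\,dt\,ds .
\]
Differentiating $q$ and substituting $t=s+\pi$ in one of the two terms gives
\[
q'(r)=\sin r\int_r^{r+\pi}\sin^{n-2}(t-r)\sin t\,dt=S\sin r\cos r .
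\]
Hence $2q(r)=S\sin^2r$, and the integral vanishes.
\end{proof}

\section{Volume Estimates}\label{sect-vol}

From now on we fix a sequence $M_j\in\mathcal{B}_n(\delta_j)$ with
$\delta_j\to0$. It suffices to prove the conclusions of our theorems along a
subsequence, so we pass to subsequences freely. Orientations play no role until
Section~\ref{sect-main}. We begin by keeping the remainder in Berger's argument.

\begin{prop}\label{prop-J}
We have $\vol(M_j)\to\omega_n$ and
\be\label{J-L1}
\int_{SM_j}\int_0^\infty|J-J_0|\,d\tau\,d\xi\to0 .
\ee
\end{prop}

\begin{proof}
Let $M\in\mathcal{B}_n(\delta)$, and let $b(r)$ be the average volume of a ball
of radius $r$ in $M$. For $\xi\in\mathcal{G}$ the open balls
$B(\gamma_\xi(0),r)$ and $B(\gamma_\xi(\pi),\pi-r)$ are disjoint. For other
$\xi$ their volumes add up to at most $2\vol(M)$. Averaging over $\xi$ gives
$b(r)+b(\pi-r)\le(1+\delta)\vol(M)$. Therefore
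\be\label{upper}
\omega_{n-1}\int_{SM}\int_0^\pi(\pi-\tau)J\,d\tau\,d\xi
=\int_0^\pi b(r)\,dr\le\frac\pi2(1+\delta)\vol(M).
\ee
With $J_0$ in place of $J$, the left side equals $\pi\omega_n/2$.

For $a>0$ we have $(\sqrt a-1)^2\le a-1-\log a$. So for $\xi\in\mathcal{G}$,
Lemma~\ref{lem-BK} gives
\[
\iint(\sqrt J-\sqrt{J_0})^2\le\iint(J-J_0),
\]
with the domain and arguments of \eqref{BK}. For other $\xi$ we use
$(\sqrt J-\sqrt{J_0})^2\le(J-J_0)+2J_0$. We average over $\xi$, use the
invariance of $d\xi$, and apply \eqref{upper}:
\be\label{deficit}
\frac{2\omega_{n-1}}{\pi}\int_{SM}\int_0^\pi(\pi-\tau)(\sqrt J-\sqrt{J_0})^2
\,d\tau\,d\xi\le(1+\delta)\vol(M)-(1-2\delta)\omega_n .
\ee
The left side is nonnegative. Thus $\vol(M_j)\to\omega_n$, and both sides tend
to zero along our sequence.

By Cauchy-Schwarz, \eqref{J-L1} holds when $\tau$ is restricted to $[0,r]$,
for any $r<\pi$. The total integral of $J$ is $\vol(M_j)/\omega_{n-1}$, which
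converges to the total integral of $J_0$. So the integral of $J$ over
$\{\tau>r\}$ converges to $\int_r^\pi J_0$. Now let $r\to\pi$.
\end{proof}

\section{Existence of a Limit}\label{sect-lim}

By \eqref{J-L1}, the average over $x\in M_j$ of
$\sup_r|\vol(B(x,r))-V(r)|$ tends to zero. Hence there are positive numbers
$\epsilon_j\to0$ such that the compact sets
\be\label{Kj}
K_j=\{x\in M_j:\ |\vol(B(x,r))-V(r)|\le\epsilon_j\text{ for all }r>0\}
\ee
satisfy $\vol(M_j\smallsetminus K_j)\le\epsilon_j$. We give $K_j$ the
restriction of the distance of $M_j$.

\subsection{Volumes of Balls in the Limit}

\begin{lem}\label{lem-lim}
A subsequence of the $K_j$ embeds in a compact metric space $Z$, in which it
converges in the Hausdorff sense to a compact set $X$. The volume measures of
the $K_j$ converge weakly to a measure $\mu$ on $X$ of total mass $\omega_n$,
and
\be\label{balls}
\mu(B(x,r))=V(r)\qquad\text{for all }x\in X,\ r>0 .
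\ee
In particular $\mu$ has full support in $X$, and $X$ has diameter at most $\pi$.
\end{lem}

\begin{proof}
Fix $r>0$. For large $j$, each ball of radius $r/2$ centered in $K_j$ has volume
at least $V(r/2)/2$. This bounds the size of $r$-separated subsets of $K_j$.
For large $j$, any two balls of radius $2$ centered in $K_j$ meet, since each
contains more than half of the volume. So Gromov's theorem applies, and we may
also assume that the measures converge.

If $x_j\in K_j$ converges to $x$, then the distribution of $d(x_j,\cdot)$ on
$K_j$ converges weakly to the distribution of $d(x,\cdot)$ under $\mu$. By
\eqref{Kj} it also converges to $dV$. This proves \eqref{balls}.
\end{proof}

\subsection{Antipodal Points}

The next lemma provides the boundary values for the trapping argument.

\begin{lem}\label{lem-antipode}
For each $x\in X$ there is an $x^*\in X$ with $d(x,x^*)=\pi$. Every such pair
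satisfies
\be\label{antipode}
d(x,y)+d(y,x^*)=\pi\qquad\text{for all }y\in X .
\ee
\end{lem}

\begin{proof}
The set of $\xi\in\mathcal{G}$ with $\gamma_\xi(0),\gamma_\xi(\pi)\in K_j$ has
measure tending to $1$. Since $\mu$ has full support, we can choose such
vectors $\xi_j$ with $\gamma_{\xi_j}(0)\to x$. Let $x^*$ be an accumulation
point of $\gamma_{\xi_j}(\pi)$.

Now suppose $d(x,x^*)=\pi$ and $0<r<d(x,y)$. The open balls $B(x,r)$ and
$B(x^*,\pi-r)$ are disjoint. By \eqref{balls} their union has full measure, so
it is dense. The point $y$ is not in the closure of the first ball, so
$d(y,x^*)\le\pi-r$. Let $r\to d(x,y)$. The opposite inequality is the triangle
inequality.
\end{proof}

\section{The Limit is a Round Sphere}\label{sect-round}

\subsection{Distance Functions along Geodesics}

For $y\in M_j$ and $\xi\in SM_j$, consider the $1$-Lipschitz function
\be
F(t)=\cos d(y,\gamma_\xi(t)),\qquad 0\le t\le\pi .
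\ee
Let $c=(F(0)+F(\pi))/2$. Then $F-c$ extends to a Lipschitz function on $\R$
that changes sign under translation by $\pi$. Its Fourier series contains only
odd frequencies. We write
\be\label{decomp}
F=c+h+G,\qquad h(t)=a\cos t+b\sin t,
\ee
where $G$ contains the frequencies $3,5,\dots$. The numbers $a,b,c$ are bounded
by an absolute constant. Since $G(\pi)=-G(0)$, the function $G$ has a zero, and
so $\sup G^2\le\pi\int_0^\pi G'^2$.

\begin{prop}\label{prop-trap}
As $j\to\infty$,
\be
\sup_{y\in K_j}\int_{SM_j}\Big(|c|+\int_0^\pi G'^2\,dt\Big)d\xi\to0 .
\ee
\end{prop}

\begin{proof}
By \eqref{antipode} and the compactness of $Z$, the quantity
$\cos d(y,x)+\cos d(y,x')$ tends to zero uniformly over all $x,x',y\in K_j$
with $d(x,x')=\pi$. Outside a set of $\xi$ whose measure tends to zero, the
endpoints of $\gamma_\xi|_{[0,\pi]}$ form such a pair $x,x'$. This proves the
statement about $c$.

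Let $Q(F)=\int_0^\pi(F'^2-F^2)\,dt$. The Fourier expansion gives Wirtinger's
inequality with a remainder:
\be\label{Wirt}
\frac89\int_0^\pi G'^2\,dt\le Q(G)=Q(F-c)\le Q(F)+2\pi|c| .
\ee
We now compute the average of $Q(F)$. The function $f=\cos d(y,\cdot)$ is
differentiable almost everywhere, with $|\nabla f|^2=\sin^2d(y,\cdot)$. The
average of $df(\xi)^2$ over a unit tangent sphere is $|\nabla f|^2/n$. By the
invariance of $d\xi$,
\be\label{mean-Q}
\int_{SM_j}Q(F)\,d\xi=\frac{\pi}{\vol(M_j)}\int_{M_j}
\Big(\frac1n\sin^2d(y,x)-\cos^2d(y,x)\Big)dx .
\ee
The right side depends only on the volumes of the balls about $y$. By
\eqref{Kj} it converges, uniformly in $y\in K_j$, to a constant multiple of
\[
\int_0^\pi\Big(\frac1n\sin^2r-\cos^2r\Big)\sin^{n-1}r\,dr
=-\frac1n\Big[\sin^nr\,\cos r\Big]_0^\pi=0 .
\]
Averaging \eqref{Wirt} finishes the proof.
\end{proof}

\subsection{The Spherical Law of Medians}

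\begin{lem}\label{lem-median}
If $x,z\in X$ and $0<d(x,z)<\pi$, then there is a $w\in X$ such that
\be\label{median}
\cos d(y,x)+\cos d(y,z)=2\cos\Big(\frac{d(x,z)}2\Big)\cos d(y,w)
\qquad\text{for all }y\in X .
\ee
\end{lem}

\begin{proof}
Almost every pair $x',z'\in M_j$ has a unique midpoint $w'$. Let $E_j(x',z')$
be the integral over $y\in K_j$ of the absolute difference of the two sides of
\eqref{median}, formed with $x',z',w'$.

For $\tau\le\pi$, the expression $F(0)+F(\tau)-2\cos(\tau/2)F(\tau/2)$ vanishes
when $F$ is replaced by $h$. Its absolute value is therefore at most
$4|c|+4\sup|G|$, and it is also at most $4$. We integrate using \eqref{polar}.
By \eqref{J-L1}, replacing $J$ by $J_0$ changes the result by $o(1)$.
Proposition~\ref{prop-trap} then gives $\iint E_j\to0$. In the same way, the
set of pairs for which one of $x',z',w'$ lies outside $K_j$ has measure tending
to zero.

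Since $\mu$ has full support, a diagonal argument yields $x_j\to x$ and
$z_j\to z$ in $K_j$, with midpoints $w_j\in K_j$, such that
$E_j(x_j,z_j)\to0$. Along a subsequence $w_j\to w\in X$. The integrands
converge uniformly on $Z$, so \eqref{median} holds for $\mu$-almost every $y$.
By continuity it holds for all $y\in X$.
\end{proof}

\begin{thm}\label{thm-round}
The space $(X,d,\mu)$ is isometric to $\Sph^n$ with its volume measure.
\end{thm}

\begin{proof}
For $x\in X$ let $\kappa_x=\cos d(x,\cdot)\in C(X)$, and let $W$ be the linear
span of these functions. Define
\[
\Big\langle\sum_ia_i\kappa_{x_i},\sum_kb_k\kappa_{z_k}\Big\rangle
=\sum_{i,k}a_ib_k\cos d(x_i,z_k).
\]
The right side is a combination of values of the first function, and also a
combination of values of the second. So this is a well defined symmetric
bilinear form on $W$. Let $\Sigma=\{\kappa_x:x\in X\}$. This is a compact
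subset of $C(X)$, and $\Sigma=-\Sigma$ by Lemma~\ref{lem-antipode}.

Suppose $0<d(x,z)<\pi$. The form is positive definite on the plane spanned by
$\kappa_x$ and $\kappa_z$, and these are unit vectors at angle $d(x,z)$.
Lemma~\ref{lem-median} says that their unit bisector belongs to $\Sigma$. By
repeated bisection and compactness, the whole arc between them belongs to
$\Sigma$. Hence the cone $[0,\infty)\cdot\Sigma$ is closed under addition and
under change of sign, so it is all of $W$.

It follows that the form is positive definite and that $\Sigma$ is its unit
sphere. The map $x\mapsto\kappa_x$ is an isometry from $X$ onto this sphere
with its angular metric. As $X$ is compact, $W$ has finite dimension. By
\eqref{balls}, $X$ has Hausdorff dimension $n$, so $X=\Sph^n$. Finally $\mu$
agrees with the volume measure on all balls, and hence is equal to it.
\end{proof}

\section{The Maps to Euclidean Space}\label{sect-map}

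We identify $X$ with $\Sph^n\subset\E^{n+1}$, and let $e_0,\dots,e_n$ be the
standard basis. Choose $y_{j,i}\in K_j$ with $y_{j,i}\to e_i$, and define
\be\label{Psi}
\Psi_j=(\Psi_j^0,\dots,\Psi_j^n):M_j\to\E^{n+1},\qquad
\Psi_j^i=\cos d(y_{j,i},\cdot).
\ee
These maps are bounded and $\sqrt{n+1}$-Lipschitz. If $x_j\in K_j$ converges to
$x\in\Sph^n$, then $\Psi_j(x_j)\to x$. In particular $|\Psi_j|\to1$ uniformly
on $K_j$.

\subsection{The Differentials are Almost Isometries}

\begin{lem}\label{lem-orth}
Let $O_j(x):\R\oplus T_xM_j\to\E^{n+1}$ be given by
$(s,v)\mapsto s\Psi_j(x)+d\Psi_j(v)$. Then $\int_{M_j}|O_j^TO_j-I|\to0$.
\end{lem}

\begin{proof}
Apply \eqref{decomp} to each component of $\Gamma=\Psi_j\circ\gamma_\xi$. This
gives $\Gamma=c+h+G$ with vector valued terms. By Proposition~\ref{prop-trap},
both $\Gamma-h$ and $\Gamma'-h'$ tend to zero in $L^1(SM_j\times[0,\pi])$. Also
$|\Gamma|\to1$ in this space. All of these functions are uniformly bounded, so
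\[
|h|^2-1=\Big(\frac{|a|^2+|b|^2}2-1\Big)+\frac{|a|^2-|b|^2}2\cos2t
+\langle a,b\rangle\sin2t
\]
tends to zero in $L^1$. Its three coefficients then tend to zero in
$L^1(SM_j)$. Hence $|h'|^2-1$ and $\langle h,h'\rangle$ tend to zero in $L^1$,
and so do $|\Gamma'|^2-1$ and $\langle\Gamma,\Gamma'\rangle$. By the invariance
of $d\xi$,
\[
\int_{SM_j}\Big(\big||d\Psi_j(\xi)|^2-|\xi|^2\big|
+\big|\langle\Psi_j,d\Psi_j(\xi)\rangle\big|\Big)d\xi\to0 .
\]
On each tangent space the two expressions are a quadratic form and a linear
form. Their norms are controlled by their $L^1$ norms on the unit sphere.
Together with $|\Psi_j|\to1$, this proves the lemma.
\end{proof}

Let $\Pi(p_0,\dots,p_n)=(p_1,\dots,p_n)$ and $P_j=\Pi\circ\Psi_j$. The
matrices $O_j$ are bounded, and they are close to orthogonal outside a set of
small volume. An orthogonal matrix has orthonormal rows, and each of its
entries equals the complementary minor up to sign. Thus
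\be\label{rows}
\int_{M_j}\big|d\Psi_j\,d\Psi_j^T+\Psi_j\Psi_j^T-I\big|\to0,\qquad
\int_{M_j}\Big||\det dP_j|-|\Psi_j^0|\Big|\to0 .
\ee

\subsection{Most Points are Covered Once}

So far it is conceivable that $\Psi_j$ covers a finely perforated half of the
sphere twice, with opposite orientations. The intrinsic flat limit would then be
the zero space. We exclude this by using the geodesics once more.

Fix a smooth $\chi:\R\to[0,1]$ that vanishes on $(-\infty,1/4]$ and equals $1$
on $[1/2,\infty)$. Let $U=\{z\in\E^n:|z|<1/2\}$. For almost every $z\in U$ set
\be\label{Nj}
N_j(z)=\sum_{x\in P_j^{-1}(z)}\chi(\Psi_j^0(x)).
\ee

\begin{lem}\label{lem-mult}
$N_j\to1$ in $L^1_{\rm loc}(U)$.
\end{lem}

\begin{proof}
By the area formula and \eqref{rows}, for $\varphi\in C_c(U)$,
\be\label{area}
\int_U\varphi N_j=\int_{M_j}\varphi(P_j)\,\chi(\Psi_j^0)\,\Psi_j^0
+o(1)\|\varphi\|_\infty .
\ee
Here and below, $o(1)$ and $C$ do not depend on $\varphi$. The integral on the
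right converges to
$\int_{\Sph^n}\varphi(\Pi p)\chi(p_0)p_0\,dp=\int_U\varphi$. So the $N_j$ are
bounded in $L^1(U)$ and converge to $1$ as distributions.

Now let $\varphi\in C_c^1(U)$ and $1\le i\le n$. Put
$\tilde\varphi=\varphi\circ\Pi$ and $Y(p)=\chi(p_0)(p_0e_i-p_ie_0)$. Then
\be\label{Y}
\langle Y(p),p\rangle=0,\qquad
\langle\nabla\tilde\varphi,Y\rangle(p)=\chi(p_0)\,p_0\,\partial_i\varphi(\Pi p).
\ee
With $\Gamma$ and $h$ as in the previous proof, we integrate the derivative of
$\tilde\varphi(\Gamma)\langle Y(\Gamma),h'\rangle$ over $[0,\pi]$. Since
$\Gamma,\Gamma',h',h''$ are bounded, we get
\[
\Big|\int_0^\pi\langle\nabla\tilde\varphi(\Gamma),\Gamma'\rangle
\langle Y(\Gamma),h'\rangle\,dt\Big|\le C\|\varphi\|_\infty .
\]
We average over $\xi$. Replacing $h'$ by $\Gamma'$ costs
$o(1)\|\nabla\varphi\|_\infty$. After this replacement, the invariance of
$d\xi$ and integration over the unit tangent spheres give
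\[
\Big|\int_{M_j}\big\langle\nabla\tilde\varphi(\Psi_j),\,
d\Psi_j\,d\Psi_j^T\,Y(\Psi_j)\big\rangle\Big|
\le C\|\varphi\|_\infty+o(1)\|\nabla\varphi\|_\infty .
\]
By \eqref{rows} and the first identity in \eqref{Y}, we may remove the factor
$d\Psi_j\,d\Psi_j^T$ at a further cost of $o(1)\|\nabla\varphi\|_\infty$. The
second identity in \eqref{Y}, together with \eqref{area} for
$\partial_i\varphi$, now yields
\be
\Big|\int_UN_j\,\partial_i\varphi\Big|
\le C\|\varphi\|_\infty+o(1)\|\nabla\varphi\|_\infty .
\ee
The result follows from Lemma~\ref{lem-Allard} in the appendix.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}}\label{sect-main}

\begin{proof}
Assume that the $M_j$ are oriented. The volumes converge by
Proposition~\ref{prop-J}, and \eqref{almost-isom} follows from
Lemma~\ref{lem-orth}. It remains to find the intrinsic flat limit.

Attach each $M_j$ to $Z$ along $K_j$. Since $K_j$ carries the restricted
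distance, the result is a separable metric space containing $Z$ and all the
$M_j$ with their own distances. We embed it in $\ell^\infty$. Because
$\vol(M_j\smallsetminus K_j)\le\epsilon_j$, slicing gives
$r_j\le\sqrt{\epsilon_j}$ such that the restriction $T_j$ of $[M_j]$ to the
closed $r_j$-neighborhood of $K_j$ is an integral current with
\be
\mass(\partial T_j)\le2\sqrt{\epsilon_j},\qquad
\mass([M_j]-T_j)\le\epsilon_j .
\ee
These neighborhoods converge to $X$ in the Hausdorff sense, so their union with
$X$ is compact. By Theorem~\ref{thm-compact}, a subsequence of the $T_j$, and
hence of the $[M_j]$, converges in the flat distance to an integral cycle $T$
supported in $X=\Sph^n$. The constancy theorem gives $T=k[\Sph^n]$ for an
integer $k$. We must show that $|k|=1$.

Formula \eqref{Psi} defines $\Psi_j$ on all of $\ell^\infty$. These maps are
uniformly Lipschitz and converge uniformly to a map that restricts to the
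inclusion on $\Sph^n$. By the homotopy formula,
$\Psi_{j\#}[M_j]\to k[\Sph^n]$ weakly in $\E^{n+1}$. Consider the signed
version of \eqref{Nj},
\be
D_j(z)=\sum_{x\in P_j^{-1}(z)}\chi(\Psi_j^0(x))\,
\operatorname{sign}\det dP_j(x).
\ee
Testing against the forms
$\varphi(\Pi p)\chi(p_0)\,dp_1\wedge\dots\wedge dp_n$ shows that $D_j\to k$ as
distributions on $U$.

For large $j$ we have $|\Psi_j^0|>1/2$ on $K_j\cap P_j^{-1}(U)$. On that set
$\chi(\Psi_j^0)\in\{0,1\}$ and $\chi'(\Psi_j^0)=0$. For $\varphi\in C^1_c(U)$,
Stokes' theorem therefore gives
\[
\Big|\int_UD_j\,\partial_i\varphi\Big|
=\Big|\int_{M_j}\varphi(P_j)\,d\big(\chi(\Psi_j^0)\big)\wedge
\bigwedge_{1\le m\le n,\ m\ne i}d\Psi_j^m\Big|
\le C\epsilon_j\|\varphi\|_\infty .
\]
So the total variation of $D_j$ tends to zero. By the Poincar\'e inequality,
$D_j\to k$ in $L^1(U)$.

Finally, $P_j(M_j\smallsetminus K_j)$ has measure at most $C\epsilon_j$.
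Outside this set every term in \eqref{Nj} is $0$ or $1$. By
Lemma~\ref{lem-mult}, exactly one term is nonzero for all $z\in U$ outside a
set whose measure tends to zero. At such points $|D_j(z)|=1$. Hence $|k|=1$.
Since $\Sph^n$ has an orientation reversing isometry,
$d_{\mathcal F}(M_j,\Sph^n)\to0$.

If no $\delta(\epsilon,n)$ existed, a sequence of counterexamples with
$\delta_j\to0$ would contradict what we have just proven.
\end{proof}

\section{Proof of Gromov-Hausdorff and Spectral Convergence}\label{sect-inj}

\begin{proof}[Proof of Theorem~\ref{thm-inj}]
Suppose $\inj(M_j)\ge\pi$ and $\vol(M_j)\le\omega_n+\delta_j$, where
$\delta_j\to0$. Then $M_j\in\mathcal{B}_n(\delta_j)$. By
Theorem~\ref{thm-Croke}(3), $M_j$ is orientable for large $j$, so
$d_{\mathcal F}(M_j,\Sph^n)\to0$ by Theorem~\ref{thm-main}.

By Theorem~\ref{thm-Croke}(2), every point of $M_j$ lies within
$C\epsilon_j^{1/n}$ of $K_j$. Theorem~\ref{thm-round} then gives
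$d_{GH}(M_j,\Sph^n)\to0$. Together with \eqref{Kj}, the same fact shows that
$\vol(B(x,r))\to V(r)$ uniformly in $x\in M_j$ and $r>0$. We may enlarge $Z$ to
a compact space containing all of the $M_j$, in which their volume measures
converge to $\mu$.

Fix $l$. By Theorem~\ref{thm-Port} we may assume that
$\lambda_l(M_j)\to\lambda\le\lambda_l(\Sph^n)$. We prove the opposite
inequality. Choose orthonormal eigenfunctions $f_{j,0},\dots,f_{j,l}$ for
$\lambda_0(M_j),\dots,\lambda_l(M_j)$. Theorem~\ref{thm-Croke}(1) gives a
uniform Sobolev inequality on unit balls, so these functions are uniformly
bounded by Moser iteration. Along a subsequence the measures $f_{j,m}\,dx$
converge weakly to $f_m\,d\mu$, with $f_m\in L^\infty(\Sph^n)$. For a unit
vector $(\alpha_m)\in\R^{l+1}$ put $u_j=\sum\alpha_mf_{j,m}$ and
$u=\sum\alpha_mf_m$. Then $\|u\|_2\le1$.

Given $\rho\in(0,\pi)$, choose a continuous $\theta\ge0$ supported in $(0,\rho)$
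with $\omega_{n-1}\int\theta\,\tau^2J_0\,d\tau=n$. Set
$\Theta=\omega_{n-1}\int\theta J_0\,d\tau$, so that $\Theta\ge n/\rho^2$. On
$M_j$ or on $\Sph^n$ define
\[
\mathcal{E}_\rho(v)=\iint\theta(d(x,z))\,(v(x)-v(z))^2\,dx\,dz .
\]
Cauchy-Schwarz along geodesics and the invariance of $d\xi$ give
\[
\int_{SM_j}\big(u_j(\gamma_\xi(\tau))-u_j(\gamma_\xi(0))\big)^2d\xi
\le\frac{\tau^2}{n\vol(M_j)}\int_{M_j}|\nabla u_j|^2 .
\]
By \eqref{polar}, \eqref{J-L1} and the bound on $u_j$, it follows that
$\mathcal{E}_\rho(u_j)\le\lambda+o(1)$. On the other hand
$\int_{M_j}\theta(d(x,z))\,dz\to\Theta$ uniformly in $x$. Expanding the square,
\be\label{energy}
\lambda\ge\lim_{j\to\infty}\mathcal{E}_\rho(u_j)
=2\Theta-2\iint\theta(d(x,z))\,u(x)u(z)\,dx\,dz
=\mathcal{E}_\rho(u)+2\Theta\,(1-\|u\|_2^2).
\ee
Letting $\rho\to0$ shows that $\|u\|_2=1$. Thus the $f_m$ are orthonormal.

On $\Sph^n$ the form $\mathcal{E}_\rho$ is nonnegative and rotation invariant,
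so it is diagonal in spherical harmonics. For each harmonic $v$, Taylor's
formula gives $\mathcal{E}_\rho(v)\to\int|\nabla v|^2$ as $\rho\to0$. By
Fatou's lemma and \eqref{energy}, $u\in W^{1,2}(\Sph^n)$ and
$\int|\nabla u|^2\le\lambda$. This holds for all unit vectors in a space of
dimension $l+1$, so $\lambda_l(\Sph^n)\le\lambda$ by the min-max principle.
The existence of $\delta(\epsilon,n,L)$ follows by contradiction as before.
\end{proof}

\section{Appendix}

The following is a form of the strong constancy lemma of Allard \cite{Allard}.
We include a proof because our statement is phrased differently. The argument
is the one used by De Philippis, De Rosa and Ghiraldin \cite{DDG}.

\begin{lem}\label{lem-Allard}
Let $U\subset\E^n$ be a ball, and let $N_j\ge0$ be bounded in $L^1(U)$. Suppose
that there are constants $C$ and $\eta_j\to0$ such that
\be\label{Allard-hyp}
\Big|\int_UN_j\,\partial_i\varphi\Big|
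\le C\|\varphi\|_\infty+\eta_j\|\nabla\varphi\|_\infty
\ee
for all $\varphi\in C_c^1(U)$ and all $i$. Then the sequence $N_j$ is
precompact in $L^1_{\rm loc}(U)$.
\end{lem}

\begin{proof}
Fix a nonnegative $\zeta\in C_c^\infty(U)$. The functions $u_j=\zeta N_j$
satisfy an estimate of the form \eqref{Allard-hyp} on all of $\E^n$. By the
Hahn-Banach and Riesz theorems,
\[
\nabla u_j=\dv A_j+b_j,
\]
where the $A_j$ are matrix valued measures whose total variation tends to zero,
and the $b_j$ are vector valued measures of bounded total variation.
Multiplying by a cutoff that equals $1$ near the support of $\zeta$, we may
assume that they are supported in a fixed compact set. After mollifying at a
scale so small that $u_j$ changes by at most $1/j$ in $L^1$, we may also assume
that everything is smooth.

Convolution with the fundamental solution of the Laplacian gives
\[
u_j=v_j+w_j,\qquad v_j=\Delta^{-1}\dv\dv A_j,\qquad w_j=\Delta^{-1}\dv b_j .
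\]
The $w_j$ are convolutions of the $b_j$ with a fixed locally integrable kernel,
so they are precompact in $L^1_{\rm loc}$. The $v_j$ tend to zero as
distributions. They also tend to zero in measure, by the Calder\'on-Zygmund
weak $(1,1)$ estimate.

Since $u_j\ge0$, the negative part of $v_j$ satisfies $v_j^-\le|w_j|$. Vitali's
theorem gives $v_j^-\to0$ in $L^1_{\rm loc}$. Integrating $|v_j|=v_j+2v_j^-$
against nonnegative test functions shows that $v_j\to0$ in $L^1_{\rm loc}$.
Hence the $u_j$ are precompact in $L^1$.
\end{proof}

\begin{thebibliography}{DDG18}

\bibitem[All86]{Allard} W.~K. Allard, \emph{An integrality theorem and a
regularity theorem for surfaces whose first variation with respect to a
parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math.
\textbf{44} (1986), 1--28.

\bibitem[AK00]{AK} L.~Ambrosio and B.~Kirchheim, \emph{Currents in metric
spaces}, Acta Math. \textbf{185} (2000), 1--80.

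\bibitem[AC92]{AC} M.~T. Anderson and J.~Cheeger, \emph{$C^\alpha$-compactness
for manifolds with Ricci curvature and injectivity radius bounded below},
J. Differential Geom. \textbf{35} (1992), 265--281.

\bibitem[Ber80]{Berger} M.~Berger, \emph{Une borne inf\'erieure pour le volume
d'une vari\'et\'e riemannienne en fonction du rayon d'injectivit\'e},
Ann. Inst. Fourier \textbf{30} (1980), 259--265.

\bibitem[Bes78]{Besse} A.~L. Besse, \emph{Manifolds all of whose geodesics are
closed}, Springer, 1978. Appendix D by M.~Berger and Appendix E by
J.~L. Kazdan.

\bibitem[Col96]{Colding} T.~H. Colding, \emph{Shape of manifolds with positive
Ricci curvature}, Invent. Math. \textbf{124} (1996), 175--191.

\bibitem[Cro80]{Croke-isop} C.~B. Croke, \emph{Some isoperimetric inequalities
and eigenvalue estimates}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13} (1980),
419--435.

\bibitem[Cro84]{Croke-volume} C.~B. Croke, \emph{Curvature free volume
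estimates}, Invent. Math. \textbf{76} (1984), 515--521.

\bibitem[Cro88]{Croke-pinching} C.~B. Croke, \emph{An isoembolic pinching
theorem}, Invent. Math. \textbf{92} (1988), 385--387.

\bibitem[DDG18]{DDG} G.~De Philippis, A.~De Rosa and F.~Ghiraldin,
\emph{Rectifiability of varifolds with locally bounded first variation with
respect to anisotropic surface energies}, Comm. Pure Appl. Math. \textbf{71}
(2018), 1123--1148.

\bibitem[Gre63]{Green} L.~W. Green, \emph{Auf Wiedersehensfl\"achen},
Ann. of Math. \textbf{78} (1963), 289--299.

\bibitem[Gro81]{Gromov} M.~Gromov, \emph{Groups of polynomial growth and
expanding maps}, Publ. Math. IH\'ES \textbf{53} (1981), 53--73.

\bibitem[HLS14]{HLS} L.-H. Huang, D.~A. Lee and C.~Sormani, \emph{Intrinsic
flat stability of the positive mass theorem for graphical hypersurfaces of
Euclidean space}, arXiv:1408.4319.

\bibitem[Por15]{Portegies} J.~W. Portegies, \emph{Semicontinuity of eigenvalues
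under intrinsic flat convergence}, Calc. Var. Partial Differential Equations
\textbf{54} (2015), 1725--1766.

\bibitem[SW11]{SW} C.~Sormani and S.~Wenger, \emph{The intrinsic flat distance
between Riemannian manifolds and other integral current spaces},
J. Differential Geom. \textbf{87} (2011), 117--199.

\bibitem[Wen07]{Wenger} S.~Wenger, \emph{Flat convergence for integral currents
in metric spaces}, Calc. Var. Partial Differential Equations \textbf{28}
(2007), 139--160.

\end{thebibliography}

\end{document}
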